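\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\Ht}{\widetilde{H}}
\newcommand{\Db}{\mathrm{D}^b}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
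\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\HP}{HP}
\DeclareMathOperator{\HN}{HC^-}

\title[Finite groups of autoequivalences of K3 surfaces]{A Realization Criterion for Finite Groups of Autoequivalences of K3 Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The finite groups of autoequivalences of a complex projective K3 surface are well understood if they fix a stability condition in Bridgeland's component. We classify them without this hypothesis. Every finite group of autoequivalences acts faithfully on the Mukai lattice, and a finite group of Hodge isometries arises in this way if and only if it fixes the central charge of a stability condition in that component. This solves the cohomological Nielsen realization problem in every Picard rank. In particular, the finite groups of symplectic autoequivalences of K3 surfaces are precisely the subgroups of the Conway group that fix a sublattice of rank at least four in the Leech lattice.
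\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $X$ be a complex projective K3 surface, and let $\Aut(\Db(X))$ be the group of exact $\CC$-linear autoequivalences of its derived category, taken up to isomorphism. This group acts on the Mukai lattice $\Ht(X,\ZZ)$ and on its algebraic part $N$. By \cite{HMS09}, its image is the group $\mathrm{O}^+(X)$ of Hodge isometries that preserve the orientation of the positive directions. Thus, we have an exact sequence
$$
1\,\to\,\Aut^0(\Db(X))\,\to\,\Aut(\Db(X))\,\to\,\mathrm{O}^+(X)\,\to\,1 .
$$

\subsection{Automorphisms and isometries}
Mukai \cite{Muk88} showed that the finite groups of symplectic automorphisms of K3 surfaces are the subgroups of the Mathieu group $M_{23}$ with at least five orbits on $24$ points. Such a group preserves a K\"ahler class, and so no class of square $-2$ is orthogonal to its invariant lattice. Farb and Looijenga \cite{FL24} proved that a condition of the same kind decides which finite groups of mapping classes of a K3 surface are realized by isometries of a Ricci-flat metric.

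\subsection{Stability conditions}
For derived categories, the K\"ahler cone is replaced by the distinguished component $\Stab^\dagger(X)$ of the space of stability conditions \cite{Bri08}. The stabilizer $\Aut(\Db(X),\sigma)$ of a point $\sigma\in\Stab^\dagger(X)$ is finite. Building on work of Gaberdiel, Hohenegger, and Volpato \cite{GHV12}, Huybrechts \cite{Huy16} classified the groups of symplectic autoequivalences that lie in such a stabilizer in terms of the Conway group $\mathrm{Co}_0$.

\subsection{The Nielsen realization problem}
Since stability conditions cannot be averaged in any obvious way, it is not clear that this classification accounts for all finite groups of autoequivalences. The Nielsen realization problem for $\Db(X)$ asks whether every finite group of autoequivalences fixes a stability condition. Fan and Lai \cite{FL23} proved this in Picard rank one, where Bayer and Bridgeland \cite{BB17} had determined $\Aut(\Db(X))$ completely. In higher Picard rank, the description of $\Aut^0(\Db(X))$ proposed in \cite{Bri08} is a conjecture. Our first result does not depend on it.

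\begin{Theorem}\label{thm: torsion}
The group $\Aut^0(\Db(X))$ is torsion-free.
\end{Theorem}

\subsection{A criterion for realization}
Finite groups of autoequivalences therefore embed into $\mathrm{O}^+(X)$, and our main result determines their images. By a \emph{root}, we mean a class $\delta\in N$ with $\delta^2=-2$.

\begin{Theorem}\label{thm: main}
For a finite subgroup $\Gamma\leq\mathrm{O}^+(X)$, the following are equivalent.
\begin{enumerate}
\item $\Gamma$ is the image of a finite subgroup of $\Aut(\Db(X))$.
\item The space $N^\Gamma_\RR$ contains a positive definite plane, and no root is orthogonal to $N^\Gamma$.
\item $\Gamma$ is the image of a subgroup of $\Aut(\Db(X),\sigma)$ for some $\sigma\in\Stab^\dagger(X)$.
\end{enumerate}
\end{Theorem}

The implications $(2)\Rightarrow(3)\Rightarrow(1)$ follow from \cite{Bri08,Har12}, as in \cite{Huy16}, and the new statement is $(1)\Rightarrow(2)$. For example, no autoequivalence of finite order acts on $\Ht(X,\ZZ)$ as the reflection in a root.

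\begin{Remark}
Given a finite group $G$ of autoequivalences, these theorems produce a group $G'\cong G$ that fixes a stability condition and has the same action on $\Ht(X,\ZZ)$. We do \emph{not} prove that $G$ is conjugate to $G'$, or that $G$ itself fixes a stability condition. Thus, we settle the realization problem at the level of cohomology, which is what the classification of the groups requires.
\end{Remark}

\subsection{The Conway group}
An autoequivalence is \emph{symplectic} if it acts trivially on $H^{2,0}(X)$. We can now remove the stability condition from Huybrechts's theorem.

\begin{Corollary}\label{cor: conway}
A finite group is isomorphic to a group of symplectic autoequivalences of some complex projective K3 surface if and only if it is isomorphic to a subgroup of $\mathrm{Co}_0$ whose invariant lattice in the Leech lattice has rank at least $4$.
\end{Corollary}

\subsection{Positive planes and Weyl chambers}
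The two halves of condition (2) are proved separately. In Section \ref{sec: shift}, we construct a homomorphism $\Aut^0(\Db(X))\to\ZZ$, and use it to show that an autoequivalence of finite order cannot rotate a positive plane in $N_\RR$.

The roots orthogonal to $N^\Gamma$ then form a finite root system, and it suffices to show that $\Gamma$ preserves one of its chambers. The obstruction is a class in the non-abelian cohomology of the Weyl group. A theorem of Chiarellotto, Lazda, and Liedtke \cite{CLL19} reduces its vanishing to the case of cyclic groups. We treat these in Section \ref{sec: chambers}, by deforming $\Db(X)$ until only a negative definite lattice of Mukai vectors survives. The generic fiber carries an invariant t-structure, and its simple objects determine the chamber.

The use of generic fibers of formal deformations to study autoequivalences goes back to Huybrechts, Macr\`\i, and Stellari \cite{HMS09}. We need non-commutative deformations, since our groups need not preserve the class of a point.

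\section*{Notations and Conventions}

We use the following notations.
$$
\begin{array}{ll}
v(E),\ (-,-) & \text{the Mukai vector and pairing; }\chi(E,F)=-(v(E),v(F))\\
N & \text{the algebraic Mukai lattice, of signature }(2,\rho(X))\\
V & H^0(X,\CC)\oplus H^{1,1}(X)\oplus H^4(X,\CC),\text{ which contains }N_\CC\\
\Phi^H & \text{the action of a Fourier--Mukai functor }\Phi\text{ on }\Ht(X,\CC)\\
\varepsilon(\Phi) & \text{the eigenvalue of }\Phi^H\text{ on }H^{0,2}(X)\\
T_A & \text{the twist by a spherical object }A\\
\OO,\ K & \CC[[t]]\text{ and }\CC((t))
\end{array}
$$
We identify Fourier--Mukai functors with their kernels, and write $\OO_\Delta$ for the kernel of the identity. Artinian rings are local $\CC$-algebras with residue field $\CC$. We write $\hom^i(E,F)$ for $\dim\Hom(E,F[i])$. The groups $\HH^i(X)=\Ext^i(\OO_\Delta,\OO_\Delta)$ have dimensions $1,22,1$ for $i=0,2,4$, and vanish otherwise.

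\section{Generalities}

In this section, we collect the results on stability conditions and Weyl groups that we need.

\subsection{The period domain}
Consider the vectors $\Omega\in N_\CC$ whose real and imaginary parts span a positive definite plane. Let $\cP^+$ be the connected component of this set that contains $\exp(i\omega)$ for $\omega$ ample, and let $\cP_0^+\subseteq\cP^+$ be the complement of the hyperplanes $\delta^\perp$, where $\delta$ runs through the roots. Let $\Aut^\dagger$ be the group of autoequivalences that preserve $\Stab^\dagger(X)$.

\begin{Theorem}[\cite{Bri08,Har12}]\label{thm: covering}
The central charge defines a Galois covering $\pi:\Stab^\dagger(X)\to\cP_0^+$ with group $\Aut^\dagger\cap\Aut^0(\Db(X))$. Moreover, $\Aut^\dagger$ surjects onto $\mathrm{O}^+(X)$.
\end{Theorem}

In particular, $\Aut(\Db(X),\sigma)$ maps isomorphically onto the stabilizer of $\pi(\sigma)$ in $\mathrm{O}^+(X)$, which is finite.

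The group $\pi_1(\cP^+)\cong\ZZ$ is generated by the loop $s\mapsto e^{2\pi is}\Omega$. For $\Omega\in\cP_0^+$, the monodromy of this loop is $[\pm2]$. The kernel of $\pi_1(\cP_0^+)\to\pi_1(\cP^+)$ is normally generated by the meridians of the hyperplanes $\delta^\perp$.

\begin{Lemma}\label{lem: meridian}
Every root $\delta$ is the Mukai vector of a spherical object. The monodromy of a meridian of $\delta^\perp$ is of the form $T_A^{\pm2}$ with $A$ spherical.
\end{Lemma}

\begin{proof}
Using line bundles, $T_{\OO_X}$, and the shift, we may assume that $\delta=(r,c,s)$ with $r>0$. Then, $\delta$ is the Mukai vector of a spherical vector bundle \cite{Kul90}.

Since $\delta^\perp\cap\cP^+$ is connected, its meridians are conjugate up to inversion, so it suffices to treat one of them. Take a small loop of vectors $\exp(\beta+i\omega)$ around a general point of $\delta^\perp$ with $\beta$ close to $c/r$ and $\omega$ ample. It lifts to the geometric chamber of \cite{Bri08}, except where it crosses the wall $(\Omega,\delta)\in\RR_{<0}$, which happens once. The two sides of this wall are boundary components of types $(A^+)$ and $(A^-)$. They are identified by $T_A^{\pm2}$, compatibly with the phase of the skyscraper sheaves, by \cite[Theorem 12.1 and the proof of Proposition 13.2]{Bri08}.
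\end{proof}

\subsection{Weyl groups and non-abelian cohomology}
Let $R$ be a finite root system with Weyl group $W$ and span $R_\RR$. Fix a chamber $C$.

\begin{Theorem}[{\cite[Theorem 4.1]{CLL19}}]\label{thm: CLL}
If a finite group $G$ acts on the Dynkin diagram of $R$, then the map of pointed sets
$$
H^1(G,W)\,\to\,H^1(G,\mathrm{GL}(R_\RR))
$$
has trivial kernel.
\end{Theorem}

\begin{Corollary}\label{cor: cyclic}
Let a finite group $G$ act on $R$ by isometries. If every element of $G$ preserves some chamber, then $G$ preserves a chamber.
\end{Corollary}

\begin{proof}
Write the action of $g$ as $w_gd_g$, where $w_g\in W$ and $d_g(C)=C$. Then, $d$ is an action of $G$ on the Dynkin diagram, and $w$ is a cocycle for it. If $g$ preserves $u(C)$ with $u\in W$, then $u^{-1}gu=d_g$. Hence, the representations $g\mapsto w_gd_g$ and $g\mapsto d_g$ have the same character, and so they are isomorphic. This says that $w$ is trivial in $H^1(G,\mathrm{GL}(R_\RR))$. By Theorem \ref{thm: CLL}, there is a single $u\in W$ with $w_gd_g=ud_gu^{-1}$ for all $g$, and $G$ preserves $u(C)$.
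\end{proof}

\section{Non-commutative deformations}\label{sec: deformations}

We now set up the deformation theory. All categories carry their natural dg enhancements, and limits are homotopy limits.

\subsection{Deformations of a variety}
Let $Y$ be a smooth projective variety, with a finite affine open cover that is closed under intersections. Let $B$ be Artinian or equal to $\OO$. A \emph{deformation} $Y_B$ consists of flat and complete associative $B$-algebras $A_U$ deforming the rings $\OO_Y(U)$, together with lifts of the restriction maps. These have to compose correctly up to conjugation by given units, which reduce to $1$ and satisfy the cocycle condition. We set
$$
\Perf(Y_B)\,:=\,\varprojlim\nolimits_U\,\Perf(A_U),
$$
and write $E\mapsto E_0$ for the derived restriction to $\Db(Y)$. Opposites and products of deformations are formed on the rings $A_U$.

For Artinian $B$, we use the following results.

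\begin{itemize}
\item[(D1)] The deformations $Y_B$ are controlled by $\HH^*(Y)$, see \cite{LV05}.
\item[(D2)] The Thomason--Neeman theory of compact generators and localization applies to $Y_B$, see \cite{LV13}. Consequently, $\Perf(Y_B)$ is a smooth and proper $B$-linear category that deforms $\Perf(Y)$, and its Hochschild homology satisfies Mayer--Vietoris for the cover. By \cite{Toe07}, its $B$-linear endofunctors are the objects of $\Perf(Y_B^{\mathrm{op}}\times Y_B)$.
\item[(D3)] The compactly generated deformations of the category $\mathrm{D}_{\mathrm{qc}}(Y)$ embed into the formal moduli problem whose tangent complex is the Hochschild complex shifted by $2$, see \cite[\S5.3]{Lur11} and \cite{BKP18}.
\end{itemize}

Since $\HH^1(X)=\HH^3(X)=0$, there is a formal deformation of $X$ over a power series ring $S$ with tangent space $\HH^2(X)$. Every deformation of the category $\Perf(X)$ over an Artinian ring $B$ is induced from it by some $S\to B$. Moreover, an equivalence has at most one $B$-linear lift between two given deformations, up to isomorphism.

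\subsection{Generic fibers}\label{subsec: generic}
Now let $B=\OO$. The rings $A_U$ are Noetherian of finite global dimension, and the restriction maps are flat, because this holds modulo $t$; compare \cite[Chapter 1]{KS12}. Hence, $\Perf(Y_\OO)$ is the limit of the categories $\Perf(Y_{\OO/t^n})$, and it has a bounded t-structure with Noetherian heart. We call the objects of the heart \emph{sheaves}, and call a sheaf \emph{flat} if it has no $t$-torsion. There are exact sequences
\begin{equation}\label{eq: ucs}
0\,\to\,\cH^i(E)/t\,\to\,\cH^i(E_0)\,\to\,\cH^{i+1}(E)[t]\,\to\,0 .
\end{equation}
By Nakayama's lemma, $E$ lies in degrees $\leq0$ if and only if $E_0$ does. If $M\neq0$ is a flat sheaf, then $M_0$ is a non-zero coherent sheaf on $Y$. If $M$ is a torsion sheaf, then $M_0$ has class zero in $K_0(Y)$. The complex $\RHom(E,F)$ is $t$-complete and reduces to $\RHom(E_0,F_0)$, so it is perfect over $\OO$.

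The \emph{generic fiber} of $\Perf(Y_\OO)$ is obtained by tensoring all morphism spaces with $K$. It is the quotient by the objects with torsion cohomology. It inherits a bounded t-structure with Noetherian heart, which we call \emph{standard}, and the class of $E_0$ in $K_0(Y)$ only depends on the image of $E$ in the generic fiber.

\subsection{Periods}
The next result gives coordinates on $S$ in which autoequivalences act linearly. The use of Goodwillie's theorem in its proof follows Pridham \cite{Pri24}.

\begin{Proposition}\label{prop: periods}
One can identify $S$ with the completed symmetric algebra of $V$ such that the following hold. Let $B$ be Artinian or $\OO$, and let $X_B$ be induced by a local homomorphism $\alpha:S\to B$.
\begin{enumerate}
\item If $E\in\Db(X)$ lifts to $X_B$, then $\alpha(v(E))=0$. The converse holds if $E$ is spherical.
\item If a Fourier--Mukai functor $\Psi$ lifts to $X_B^{\mathrm{op}}\times X_B$, then $\alpha$ vanishes on $(\Psi^H-\varepsilon(\Psi))(V)$.
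\item Every $\Phi\in\Aut(\Db(X))$ lifts, uniquely up to isomorphism, to an autoequivalence of the formal deformation over $S$. The lift is semi-linear for the automorphism $\varphi$ of $S$ that is given by $\varepsilon(\Phi)^{-1}\Phi^H$ on $V$.
\end{enumerate}
\end{Proposition}

\begin{proof}
It suffices to consider Artinian $B$. Put $\cC=\Perf(X_B)$. Periodic cyclic homology over $\CC$ is invariant under nilpotent extensions of algebras \cite{Goo85}. By Mayer--Vietoris, we obtain
$$
\HP_0(\cC/\CC)\,\cong\,\HP_0(\Perf(X)/\CC)\,\cong\,\Ht(X,\CC),
$$
where we normalize the last isomorphism so that Chern characters become Mukai vectors. The Hochschild homology of $X$ lies in degrees $-2,0,2$. Thus, $\HH_*(\cC/B)$ is free over $B$ and lies in the same degrees, and the natural map
$$
\Ht(X,\CC)\otimes B\,\to\,\HP_0(\cC/B)
$$
is an isomorphism by Nakayama's lemma. The quotient of $\HP_0(\cC/B)$ by its submodule $\HN_0(\cC/B)$ is $\HH_{-2}(\cC/B)$, which is free of rank one. It is generated by a fixed non-zero class $\eta\in H^{0,2}(X)$. We obtain a linear map $\lambda:\Ht(X,\CC)\to B$ with $\lambda(\eta)=1$ such that $\HN_0(\cC/B)=\ker(\lambda\otimes1)$. It is compatible with base change, so it is induced from a map to $S$.

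The restriction $\lambda|_V$ takes values in the maximal ideal of $S$. Up to sign, its derivative is the cap product
$$
\HH^2(X)\times\HH_0(X)\,\to\,\HH_{-2}(X),
$$
see \cite{Get93,PVV18}. This pairing is perfect by Serre duality, since $\omega_X$ is trivial. Hence, $\lambda|_V$ identifies $S$ with the completed symmetric algebra of $V$.

The Chern character of a lift of $E$ lies in $\HN_0(\cC/\CC)$. Its image in $\HP_0(\cC/B)$ is $v(E)\otimes1$, and so $\alpha(v(E))=0$. If $E$ is spherical, then it is rigid and has a one-dimensional obstruction space \cite{Low05}. The locus over which it lifts is therefore defined by one element $f$ of the maximal ideal of $S$. We have just seen that $f$ divides $v(E)$, which is a non-zero linear form. Thus, $f$ and $v(E)$ generate the same ideal, which proves (1).

Next, consider an endofunctor of $\cC$ that lifts $\Psi$ and is semi-linear for an endomorphism $\varphi$ of $B$. It acts on $\HP_0(\cC/B)$ by $\Psi^H\otimes\varphi$ and preserves $\HN_0(\cC/B)$. Applying it to $x\otimes1-\eta\otimes\lambda(x)$ gives
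\begin{equation}\label{eq: equivariance}
\lambda(\Psi^Hx)\,=\,\varepsilon(\Psi)\,\varphi(\lambda(x))\qquad\text{for all }x\in V .
\end{equation}
For $\varphi=\mathrm{id}$, this is (2).

Finally, let $B=S/\mathfrak{m}^n$, and change the identification of the closed fiber of $\cC$ by $\Phi$. The result is again induced from $S$, which means that $\Phi$ has a lift that is semi-linear for some $\varphi$. By \eqref{eq: equivariance}, $\varphi$ is the automorphism in (3). The lifts for the various $n$ are unique up to isomorphism, so they form a compatible system. This system is unique as well, because the automorphism groups $(S/\mathfrak{m}^n)^\times$ of the lifts surject onto each other.
\end{proof}

\section{Cohomologically trivial autoequivalences}

In this section, we prove Theorem \ref{thm: torsion} by deforming to Picard rank one. Some care is needed, because an autoequivalence such as $T_A^2$ becomes trivial on the general fiber of a deformation. We show that this cannot happen to a non-trivial autoequivalence of finite order.

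\begin{proof}[Proof of Theorem \ref{thm: torsion}]
Let $\Phi\in\Aut^0(\Db(X))$ satisfy $\Phi^n\cong\mathrm{id}$. Choose a projective family of K3 surfaces $\cX\to T$ over a smooth connected affine curve, with $\cX_0=X$ and with very general fiber of Picard rank one. We freely shrink $T$ around $0$ and replace it by finite covers. In particular, we may assume that $\omega_{\cX/T}$ is trivial.

By Proposition \ref{prop: periods}(3), the kernel of $\Phi$ lifts to all infinitesimal neighborhoods of $0$. Its self-extensions are those of $\OO_\Delta$. Therefore, the algebraic space of simple complexes on $\cX\times_T\cX$, see \cite{Lie06}, is \'etale over $T$ at this kernel, and the same holds along $\OO_\Delta$. We may thus extend $\Phi$ to a kernel $P$ over $T$ whose $n$-th convolution power is $\OO_\Delta$.

In Picard rank one, $\Aut^0$ is the product of $\ZZ$ with a free group \cite{BB17}. Hence, $P$ is isomorphic to $\OO_\Delta$ on a very general fiber. It follows that there is an isomorphism $u:\OO_\Delta\to P$ over a dense open subset $T^\circ\subseteq T$.

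The obstruction to an action of $\ZZ/n$ on $\Perf(\cX)$ with generator $P$ lies in $H^3(\ZZ/n,\OO(T)^\times)=\mu_n$. It dies under inflation to $G:=\ZZ/n^2$, compare \cite{BO23}, and so $G$ acts. Over $T^\circ$, this action is given by a class in $H^2(G,\OO(T^\circ)^\times)$. After taking a root of a unit on $T^\circ$ and rescaling $u$, we may assume that $u$ trivializes the action.

Let $\cC$ be the category of $G$-equivariant objects, which is smooth and proper over $T$. Its Hochschild homology modules are locally free, and the Hodge--de\thinspace Rham spectral sequence degenerates \cite{Mat20}. The vector bundle $\HP_0(\cC/T)$ carries the Gauss--Manin connection, which is functorial for $T$-linear functors \cite{PVV18}. Over $T^\circ$, the category $\cC$ is a product of copies of $\Perf(\cX_{T^\circ})$, indexed by the characters $\psi$ of $G$. In particular, $\HH_i(\cC/T)=0$ for $i>2$, and $\HH_2(\cC/T)$ is a subbundle of $\HP_0(\cC/T)$.

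The projections onto the factors induce horizontal endomorphisms $e_\psi$ of $\HP_0(\cC/T)$ over $T^\circ$, which preserve this subbundle. A horizontal section of a bundle with connection on $T$ has no poles. Thus, the $e_\psi$ extend over $T$, and they preserve $\HH_2(\cC/T)$.

On the other hand, the orbifold decomposition of Hochschild homology and the trivialization of $\omega_{\cX/T}$ give
$$
\HH_2(\cC/T)\,\cong\,\Bigl(\,\bigoplus_{i\in G}\Hom(\OO_\Delta,P^i)\Bigr)^G .
$$
Over $T^\circ$, the right hand side is the group algebra of $G$ on the generator $u$, and the $e_\psi$ act by multiplication with its primitive idempotents. The element $1$ is defined over $T$. Hence, so are the $e_\psi(1)$, as well as their $\CC$-linear combinations $u$ and $u^{-1}$. We obtain morphisms $\OO_\Delta\to P$ and $P\to\OO_\Delta$ over $T$. They are mutually inverse, because both objects have endomorphism ring $\OO(T)$. Restricting to $0$, we find $\Phi\cong\mathrm{id}$.
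\end{proof}

\section{The shift homomorphism and positive planes}\label{sec: shift}

The purpose of this section is to prove the first half of condition (2).

\subsection{The shift homomorphism}
We measure the shift of an autoequivalence after a general deformation. This differs from the shifting numbers of Fan and Filip \cite{FF23}, which are taken on $\Db(X)$ itself.

\begin{Proposition}\label{prop: shift}
There exists a homomorphism $k:\Aut^0(\Db(X))\to\ZZ$ such that
\begin{enumerate}
\item $k([2])=1$,
\item $k$ is invariant under conjugation by $\Aut(\Db(X))$, and
\item $k(T_A^2)=0$ for every spherical object $A$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Choose $\alpha:S\to\OO$ that is injective on $V$. The category $\Perf(X_\OO^{\mathrm{op}}\times X_\OO)$ is monoidal under convolution, and we let $\mathcal{E}$ be its generic fiber.

We first describe the non-zero flat sheaves $M$. By Proposition \ref{prop: periods}(2), the action of $M_0$ on $V$ is the scalar $c:=\varepsilon(M_0)$. This scalar is rational because $N\subset V$, so $M_0$ acts by $c$ on all of $\Ht(X,\CC)$. Thus, $\mathrm{ch}(M_0)=c\cdot\mathrm{ch}(\OO_\Delta)$. Since $M_0$ is a non-zero sheaf, we have $c>0$, and the support of $M_0$ has dimension $2$. Its fundamental cycle $Z$ is homologous to $c\Delta$, so some component of $Z$ dominates the first factor. Let $\omega_1,\omega_2$ be the two pull-backs of a symplectic form on $X$. Then,
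$$
\int_Z(\omega_1-\omega_2)\wedge\overline{(\omega_1-\omega_2)}\,=\,0 ,
$$
and so $\omega_1=\omega_2$ on every component of $Z$. Hence, a component that dominates the first factor also dominates the second one. It follows that, for general $x\in X$, the functor $M_0$ sends $\OO_x$ to a sheaf of finite length, whose support avoids any given proper closed subset.

Now let $M'$ be another non-zero flat sheaf. By the above, $M'_0\circ M_0$ sends $\OO_x$ to a sheaf for general $x$. Therefore, the support of $\cH^i(M'_0\circ M_0)$ does not dominate the first factor if $i\neq0$. By \eqref{eq: ucs} and the previous paragraph, $\cH^i(M'\circ M)$ is torsion for $i\neq0$. Moreover, $M'\circ M$ acts on cohomology by a non-zero scalar. Thus, in $\mathcal{E}$, the convolution of two non-zero objects of the heart is a non-zero object of the heart. It follows that the lowest and the highest degree of non-zero cohomology are both additive under convolution. In particular, every invertible object of $\mathcal{E}$ lies in a single degree.

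Let $\Phi\in\Aut^0(\Db(X))$. By Proposition \ref{prop: periods}(3), it has a unique $S$-linear lift $\Phi_S$. The image of $\Phi_S$ in $\mathcal{E}$ is invertible, so it is a shift of a flat sheaf $M$. The shift is even, because $\Phi^H=\mathrm{id}$ and $c>0$. We write this image as $M[2k(\Phi)]$. Then, $k$ is a homomorphism that satisfies (1).

The complex $\RHom(\OO_\Delta,\Phi_S)$ is perfect over $S$ and has Euler characteristic $24$. Let $I(\Phi)\neq\emptyset$ be the set of degrees in which its cohomology has positive rank. Since $\Ext^i(\OO_\Delta,M_0)=0$ for $i\notin[0,4]$, semi-continuity gives
$$
I(\Phi)\,\subseteq\,[-2k(\Phi),\,4-2k(\Phi)] .
$$
Thus, $k(\Phi)$ is determined by the sets $I(\Phi^m)$ for $m\geq1$. These are invariant under conjugation, because every autoequivalence lifts semi-linearly over $S$. This proves (2).

For (3), the cone of $\OO_\Delta\to T_A^{2m}$ is an iterated extension of the objects $(A^\vee\boxtimes A)[1-j]$ with $0\leq j<2m$. The graded space $\Ext^*(\OO_\Delta,A^\vee\boxtimes A)$ is a shift of $\Ext^*(A,A)$. Hence, $\hom^i(\OO_\Delta,T_A^{2m})\leq2$ for $i\notin[0,4]$. On the other hand, the ranks of $\RHom(\OO_\Delta,(T_A^{2m})_S)$ add up to at least $24$, and they lie in an interval of five degrees that starts at $-2mk(T_A^2)$. By semi-continuity, this interval meets $[0,4]$ for every $m$, and so $k(T_A^2)=0$.
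\end{proof}

\subsection{Rotations of positive planes}
We now compare $k$ with the winding number in the period domain.

\begin{Proposition}\label{prop: plane}
Let $G\leq\Aut(\Db(X))$ be finite. Then, $N_\RR^G$ contains a positive definite plane.
\end{Proposition}

\begin{proof}
The finite group $G$ has a fixed point in the symmetric space of positive planes in $N_\RR$, and it preserves orientations. Hence, there is an $\Omega\in\cP^+$ that is an eigenvector for all of $G$. Let $g\in G$ have order $n$, put $\gamma=g^H$, and write $\gamma\Omega=e^{2\pi i\theta}\Omega$. We have to show that $\theta\in\ZZ$.

For a loop $\ell$ in $\cP_0^+$, let $\mu(\ell)\in\Aut^0(\Db(X))$ be its monodromy, and let $w(\ell)\in\pi_1(\cP^+)=\ZZ$ be its class. By Lemma \ref{lem: meridian} and Proposition \ref{prop: shift}, the homomorphism $k\circ\mu$ vanishes on all meridians, and it is $\pm1$ on the loop $s\mapsto e^{2\pi is}\Omega_0$. Therefore, $k\circ\mu=\pm w$.

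By Theorem \ref{thm: covering}, there is a $\Phi\in\Aut^\dagger$ with $\Phi^H=\gamma$. Choose $\sigma\in\Stab^\dagger(X)$ and a path from $\sigma$ to $\Phi(\sigma)$, with image $p$ in $\cP_0^+$. The paths $p,\gamma p,\dots,\gamma^{n-1}p$ compose to a loop $\ell$ with monodromy $\Phi^n$. Inside $\cP^+$, we can deform $p$ through paths from a point to its image under $\gamma$ until it starts at $\Omega$. It is then homotopic to $s\mapsto e^{2\pi i(\theta+j)s}\Omega$ for some $j\in\ZZ$. Thus,
$$
k(\Phi^n)\,=\,\pm w(\ell)\,=\,\pm n(\theta+j).
$$
Finally, write $\Phi=gh$ with $h\in\Aut^0(\Db(X))$. Since $g^n=1$, the element $\Phi^n$ is a product of $n$ conjugates of $h$. Hence, $k(\Phi^n)=nk(h)$, and $\theta$ is an integer.
\end{proof}

\section{Invariant t-structures and Weyl chambers}\label{sec: chambers}

This section is devoted to the following result.

\begin{Theorem}\label{thm: chamber}
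Let $g\in\Aut(\Db(X))$ have finite order, and let $L\subset N$ be a primitive, negative definite sublattice that is stable under $g^H$. Then, there is a $g^H$-invariant linear form on $L$ that vanishes on no root of $L$.
\end{Theorem}

\subsection{The category attached to \texorpdfstring{$L$}{L}}
\providecommand{\texorpdfstring}[2]{#1}
Let $n$ be the order of $g$, let $\zeta$ be a primitive $n$-th root of unity, and let $\varphi$ be the automorphism of $S$ that Proposition \ref{prop: periods}(3) attaches to $g$. Choose a basis $x_i$ of $V/L_\CC$ and pairwise distinct positive integers $a_i$ with $\varphi(x_i)=\zeta^{a_i}x_i$. Define $\alpha:S\to\OO$ by $\alpha(L)=0$ and $\alpha(x_i)=t^{a_i}$. Then, $\alpha$ intertwines $\varphi$ with $t\mapsto\zeta t$, and its kernel on $N$ is $L$.

Let $\cD$ be the generic fiber of $\Perf(X_\OO)$, with its standard t-structure $(\cD^{\leq0},\cD^{\geq0})$. For $E\in\cD$, we put $v(E):=v(E_0)$.

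\begin{Lemma}\label{lem: D}
The category $\cD$ has the following properties.
\begin{enumerate}
\item We have $v(E)\in L$ for all $E\in\cD$, and every root of $L$ is of this form.
\item We have $\chi(E,F)=-(v(E),v(F))$ and $\hom^i(E,F)=\hom^{2-i}(F,E)$.
\item There is an exact autoequivalence $\tilde g$ of $\cD$ with $v(\tilde gE)=g^Hv(E)$, such that $\bigcap_{i\in\ZZ}\tilde g^i\cD^{\leq0}$ contains $\cD^{\leq-m}$ for some $m$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Claim (1) follows from Proposition \ref{prop: periods}(1) and Lemma \ref{lem: meridian}.

The formula for $\chi$ holds because $\RHom(E,F)$ is perfect over $\OO$. The Serre functor of $\Perf(X_{\OO/t^r})$ lifts $[2]$, so it is isomorphic to $[2]$. Hence, $\RHom(E,F)^\vee$ and $\RHom(F,E)[2]$ are isomorphic modulo $t^r$ for all $r$, and so their cohomology modules have the same ranks. This proves (2).

By Proposition \ref{prop: periods}(3), $g$ lifts to an autoequivalence $\tilde g$ of $\Perf(X_\OO)$ that is semi-linear for $t\mapsto\zeta t$. The finitely many functors $g^i$ have bounded cohomological amplitude. Since $E$ lies in degrees $\leq0$ if and only if $E_0$ does, we obtain (3).
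\end{proof}

\begin{Lemma}\label{lem: brick}
Let $E$ lie in the heart of a t-structure on $\cD$. If $v(E)\neq0$ and $\End(E)$ is a division algebra, then $\End(E)=K$, $\hom^1(E,E)=0$, and $v(E)$ is a root.
\end{Lemma}

\begin{proof}
Since $K=\CC((t))$, we have $\End(E)=K(\varpi)$ with $\varpi^d=t$ for some $d\geq1$. This field acts on the standard cohomology objects of $E$. Represent such an object by a flat sheaf $M$. After replacing $M$ by $\sum_{i<d}\varpi^iM$, we may assume that it is stable under $\varpi$. Then, $M/tM$ is an iterated extension of $d$ copies of $M/\varpi M$. Therefore, $v(E)=dy$ for some non-zero $y\in L$. As $L$ is even and negative definite, Lemma \ref{lem: D}(2) gives
$$
2d^2\,\leq\,-d^2y^2\,=\,\chi(E,E)\,=\,2d-\hom^1(E,E),
$$
and the assertions follow.
\end{proof}

\subsection{Positive t-structures}

\begin{Definition}
A bounded t-structure on $\cD$ is \emph{positive} if there is a linear form $\theta:L\to\ZZ$ such that $\theta(v(E))>0$ for all non-zero objects $E$ of its heart.
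\end{Definition}

The heart of a positive t-structure has finite length, and Lemma \ref{lem: brick} applies to its simple objects. In any heart, non-isomorphic simple objects $A,A'$ satisfy
\begin{equation}\label{eq: obtuse}
\chi(A,A')\,=\,-\hom^1(A,A')\,\leq\,0 .
\end{equation}

\begin{Lemma}\label{lem: standard}
The standard t-structure is positive.
\end{Lemma}

\begin{proof}
A non-zero object of the standard heart has the Mukai vector of a non-zero coherent sheaf, so this vector is non-zero.

Suppose that some object has infinite length. Since the heart is Noetherian, there is then an object $E$ of infinite length all of whose proper quotients have finite length. Every non-zero subobject $E'\subseteq E$ has the same two properties. Hence, the non-zero endomorphisms of $E'$ are injective, and $\End(E')$ is a division algebra. By Lemma \ref{lem: brick}, $v(E')$ is a root. But $E$ has an infinite strictly decreasing chain of subobjects, whose Mukai vectors are pairwise distinct. This is impossible, as $L$ has only finitely many roots.

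Thus, the heart has finite length. A linear relation among the Mukai vectors of the simple objects can be written as $v(E)=v(F)$, where $E$ and $F$ are semi-simple with no common summand. By \eqref{eq: obtuse}, we have $\chi(E,E)=\chi(E,F)\leq0$. So $v(E)=v(F)=0$, and $E=F=0$. The Mukai vectors of the simple objects are therefore linearly independent, and a suitable $\theta$ exists.
\end{proof}

Let $A$ be a simple object in the heart $\cH$ of a positive t-structure. Since $\hom^1(A,A)=0$, the direct sums of copies of $A$ form the torsion-free class of a torsion pair in $\cH$. The \emph{tilt at $A$} is the associated bounded t-structure. Its objects of degree $\geq1$ are generated under extensions by $A$ and the previous objects of degree $\geq1$. Its heart is generated under extensions by $A[1]$ and the objects $E\in\cH$ with $\Hom(E,A)=0$.

\begin{Lemma}\label{lem: tilt}
The tilt at $A$ is positive.
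\end{Lemma}

\begin{proof}
Let $s$ be the reflection in the root $\delta=v(A)$. We claim that $\theta\circ s$ has the required property. First, $s(v(A[1]))=\delta$. Next, let $E\in\cH$ be non-zero with $\Hom(E,A)=0$. The evaluation map $\Hom(A,E)\otimes A\to E$ is injective, and its cokernel $E'$ is non-zero. By Lemma \ref{lem: D}(2),
$$
s(v(E))\,=\,v(E)-\chi(E,A)\,\delta\,=\,v(E')+\hom^1(E,A)\,\delta ,
$$
and $\theta$ is positive on this vector.
\end{proof}

\subsection{An invariant t-structure}
The next argument replaces the use of greatest common divisors in Garside theory. The descent by simple tilts is modelled on that of Aihara and Mizuno \cite{AM17}.

\begin{Proposition}\label{prop: invariant}
There is a positive t-structure on $\cD$ that is preserved by $\tilde g$.
\end{Proposition}

\begin{proof}
Put $\cU=\bigcap_i\tilde g^i\cD^{\leq0}$, and let $\cV$ be the category of objects $F$ with $\Hom(\cU,F)=0$. It is preserved by $\tilde g$, and it is closed under extensions and $[-1]$. By Lemmas \ref{lem: D}(3) and \ref{lem: standard}, there are a positive t-structure $(\cD_0^{\leq0},\cD_0^{\geq0})$ and an $m\geq0$ with
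$$
\cD_0^{\geq1}\,\subseteq\,\cV\,\subseteq\,\cD_0^{\geq1-m}.
$$
If $m=0$, we are done. Otherwise, put $\cV'=\cV\cap\cD_0^{\geq0}$. We then have $\cV'\subseteq\cV\subseteq\cV'[m-1]$. By induction on $m$, it suffices to show that $\cV'$ is the category of objects of degree $\geq1$ for a positive t-structure.

Suppose that we have constructed positive t-structures with hearts $\cH_0,\dots,\cH_j$ and with
$$
\cD_0^{\geq1}\subseteq\dots\subseteq\cD_j^{\geq1}\,\subsetneq\,\cV'.
$$
Choose $F\in\cV'$ outside $\cD_j^{\geq1}$. Since $\cV'\subseteq\cD_0^{\geq0}\subseteq\cD_j^{\geq0}$, the lowest cohomology object of $F$ for the $j$-th t-structure lies in degree $0$. Let $A_j$ be a simple subobject of it. For every $E\in\cD_j^{\leq0}$, the map $\Hom(E,A_j)\to\Hom(E,F)$ is injective. Both $\cU$ and $\cD_0^{\leq-1}$ are contained in $\cD_j^{\leq0}$, because they are left orthogonal to $\cV'$. It follows that $A_j\in\cV'$. We take the tilt at $A_j$ as the next t-structure. It is positive by Lemma \ref{lem: tilt}, and $\cD_{j+1}^{\geq1}\subseteq\cV'$.

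It remains to see that this process stops. Let $j<l$. Then, $A_j\in\cD_l^{\geq1}$ and $A_j[1]\in\cD_0^{\leq-1}\subseteq\cD_l^{\leq0}$, so that $A_j[1]\in\cH_l$. A linear form that is positive on $\cH_l$ is therefore negative on $v(A_j)$ and positive on $v(A_l)$. Thus, the $v(A_j)$ are pairwise distinct roots of $L$, and there are only finitely many of these.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: chamber}]
Let $\cH$ be the heart of the t-structure in Proposition \ref{prop: invariant}, and let $\theta$ be positive on it. The form $\bar\theta=\sum_{i=1}^{n}\theta\circ(g^H)^i$ is invariant, and it is also positive on $\cH$.

Let $\delta\in L$ be a root. By Lemma \ref{lem: D}(1), we can write $\delta=v(E)-v(F)$, where $E,F\in\cH$ are semi-simple with no common summand. By \eqref{eq: obtuse},
$$
2\,=\,\chi(E,E)+\chi(F,F)-2\chi(E,F)\,\geq\,\chi(E,E)+\chi(F,F).
$$
A non-zero object of $\cH$ contributes at least $2$ to the right hand side. Hence, exactly one of $E$ and $F$ is non-zero, and $\bar\theta(\delta)\neq0$.
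\end{proof}

\section{The realization criterion}

We can now prove the remaining results from the introduction.

\begin{proof}[Proof of Theorem \ref{thm: main}]
Assume that $\Gamma$ is the image of a finite group $G$. By Proposition \ref{prop: plane}, $N^\Gamma_\RR$ contains a positive plane. The orthogonal complement $L$ of $N^\Gamma$ in $N$ is therefore negative definite, and its roots form a finite root system $R$. Suppose that $R\neq\emptyset$. By Theorem \ref{thm: chamber}, every element of $G$ preserves a chamber of $R$. By Corollary \ref{cor: cyclic}, so does $G$. Averaging a vector in this chamber, we obtain a non-zero invariant vector in $L_\RR$. This contradicts $L^\Gamma=0$, and establishes $(1)\Rightarrow(2)$.

Next, assume (2). A very general positive plane in $N^\Gamma_\RR$ is orthogonal to no root. A suitably oriented basis of it defines a point $\Omega\in\cP_0^+$ that is fixed by $\Gamma$. Choose $\sigma\in\Stab^\dagger(X)$ above $\Omega$. By Theorem \ref{thm: covering}, $\Aut(\Db(X),\sigma)$ maps isomorphically onto the stabilizer of $\Omega$, which contains $\Gamma$. This gives (3). Finally, $(3)\Rightarrow(1)$ holds because $\Aut(\Db(X),\sigma)$ is finite.
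\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: conway}]
The main theorem of \cite{Huy16} states that the subgroups of $\mathrm{Co}_0$ in question are, up to isomorphism, the groups of symplectic autoequivalences that fix a point of $\Stab^\dagger(X)$ for some $X$. Let $G$ be any finite group of symplectic autoequivalences. By Theorem \ref{thm: torsion}, it is isomorphic to its image $\Gamma$. By Theorem \ref{thm: main}, $\Gamma$ lifts isomorphically to some $\Aut(\Db(X),\sigma)$, and this lift is again symplectic.
\end{proof}

\begin{thebibliography}{GHV12}

\bibitem[AM17]{AM17} T.~Aihara and Y.~Mizuno, \emph{Classifying tilting complexes over preprojective algebras of Dynkin type}, Algebra Number Theory \textbf{11} (2017).

\bibitem[BB17]{BB17} A.~Bayer and T.~Bridgeland, \emph{Derived automorphism groups of K3 surfaces of Picard rank 1}, Duke Math. J. \textbf{166} (2017).

\bibitem[BO23]{BO23} T.~Beckmann and G.~Oberdieck, \emph{On equivariant derived categories}, Eur. J. Math. \textbf{9} (2023).

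\bibitem[BKP18]{BKP18} A.~Blanc, L.~Katzarkov, and P.~Pandit, \emph{Generators in formal deformations of categories}, Compos. Math. \textbf{154} (2018).

\bibitem[Bri08]{Bri08} T.~Bridgeland, \emph{Stability conditions on K3 surfaces}, Duke Math. J. \textbf{141} (2008).

\bibitem[CLL19]{CLL19} B.~Chiarellotto, C.~Lazda, and C.~Liedtke, \emph{A N\'eron--Ogg--Shafarevich criterion for K3 surfaces}, Proc. Lond. Math. Soc. \textbf{119} (2019).

\bibitem[FF23]{FF23} Y.-W.~Fan and S.~Filip, \emph{Asymptotic shifting numbers in triangulated categories}, Adv. Math. \textbf{428} (2023).

\bibitem[FL23]{FL23} Y.-W.~Fan and K.-W.~Lai, \emph{Nielsen realization problem for Bridgeland stability conditions on generic K3 surfaces}, preprint (2023).

\bibitem[FL24]{FL24} B.~Farb and E.~Looijenga, \emph{The Nielsen realization problem for K3 surfaces}, J. Differential Geom. \textbf{127} (2024).

\bibitem[GHV12]{GHV12} M.~Gaberdiel, S.~Hohenegger, and R.~Volpato, \emph{Symmetries of K3 sigma models}, Commun. Number Theory Phys. \textbf{6} (2012).

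\bibitem[Get93]{Get93} E.~Getzler, \emph{Cartan homotopy formulas and the Gauss--Manin connection in cyclic homology}, Israel Math. Conf. Proc. \textbf{7} (1993).

\bibitem[Goo85]{Goo85} T.~Goodwillie, \emph{Cyclic homology, derivations, and the free loopspace}, Topology \textbf{24} (1985).

\bibitem[Har12]{Har12} H.~Hartmann, \emph{Cusps of the K\"ahler moduli space and stability conditions on K3 surfaces}, Math. Ann. \textbf{354} (2012).

\bibitem[Huy16]{Huy16} D.~Huybrechts, \emph{On derived categories of K3 surfaces, symplectic automorphisms and the Conway group}, Adv. Stud. Pure Math. \textbf{69} (2016).

\bibitem[HMS09]{HMS09} D.~Huybrechts, E.~Macr\`\i, and P.~Stellari, \emph{Derived equivalences of K3 surfaces and orientation}, Duke Math. J. \textbf{149} (2009).

\bibitem[KS12]{KS12} M.~Kashiwara and P.~Schapira, \emph{Deformation quantization modules}, Ast\'erisque \textbf{345} (2012).

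\bibitem[Kul90]{Kul90} S.~Kuleshov, \emph{An existence theorem for exceptional bundles on K3 surfaces}, Math. USSR-Izv. \textbf{34} (1990).

\bibitem[Lie06]{Lie06} M.~Lieblich, \emph{Moduli of complexes on a proper morphism}, J. Algebraic Geom. \textbf{15} (2006).

\bibitem[Low05]{Low05} W.~Lowen, \emph{Obstruction theory for objects in abelian and derived categories}, Comm. Algebra \textbf{33} (2005).

\bibitem[LV05]{LV05} W.~Lowen and M.~Van den Bergh, \emph{Hochschild cohomology of abelian categories and ringed spaces}, Adv. Math. \textbf{198} (2005).

\bibitem[LV13]{LV13} W.~Lowen and M.~Van den Bergh, \emph{On compact generation of deformed schemes}, Adv. Math. \textbf{244} (2013).

\bibitem[Lur11]{Lur11} J.~Lurie, \emph{Derived algebraic geometry X: Formal moduli problems} (2011).

\bibitem[Mat20]{Mat20} A.~Mathew, \emph{Kaledin's degeneration theorem and topological Hochschild homology}, Geom. Topol. \textbf{24} (2020).

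\bibitem[Muk88]{Muk88} S.~Mukai, \emph{Finite groups of automorphisms of K3 surfaces and the Mathieu group}, Invent. Math. \textbf{94} (1988).

\bibitem[PVV18]{PVV18} A.~Petrov, D.~Vaintrob, and V.~Vologodsky, \emph{The Gauss--Manin connection on the periodic cyclic homology}, Selecta Math. \textbf{24} (2018).

\bibitem[Pri24]{Pri24} J.~P.~Pridham, \emph{Semiregularity as a consequence of Goodwillie's theorem}, Forum Math. Sigma \textbf{12} (2024).

\bibitem[To\"e07]{Toe07} B.~To\"en, \emph{The homotopy theory of dg-categories and derived Morita theory}, Invent. Math. \textbf{167} (2007).

\end{thebibliography}

\end{document}
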